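\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}

\begin{document}
\title{Most words are surjective on simple groups of bounded rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a combinatorial condition which makes a word surjective on all large finite simple groups of Lie type of bounded rank, and prove that almost all words satisfy it. We also show that almost every commutator word is surjective on all adjoint simple algebraic groups, and in particular on $\PGL_m(\C)$ for every $m$.
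\end{abstract}

An element $w$ of the free group $F_d$ on $x_1,\ldots,x_d$ defines a map $G^d\to G$ for every group $G$. We say that $w$ is \emph{surjective on $G$} if this map is onto.

The image of a word in a finite simple group can be very small. Kassabov and Nikolov~\cite{KN} found words whose only nontrivial values are the $3$-cycles or the transvections, and Lubotzky~\cite{Lu} then showed that every automorphism-invariant subset containing $1$ is an image. These words depend on the group. Shalev suggested that a fixed word should be surjective on large simple groups unless it is a proper power (see~\cite{BGG}), but Jambor, Liebeck and O'Brien~\cite{JLO} found non-powers which fail on infinitely many groups $\PSL_2(q)$.

Surjectivity has been proved for special families, such as the commutator~\cite{LOST}, products of two words in disjoint variables~\cite{LST1}, and Engel words on $\PSL_2(q)$~\cite{BGG}. A word with coprime exponent sums is trivially surjective on every group, and this accounts for a positive proportion of all words~\cite{LST2}. Larsen~\cite{La} proved that almost all words take \emph{almost} all values in large groups with a given root system and characteristic. In this paper we show that almost all words take \emph{all} values.

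A \emph{random word} of length $n$ is a product of $n$ independent letters, each uniformly distributed on $\{x_1^{\pm1},\ldots,x_d^{\pm1}\}$. A \emph{random commutator word} is a random word of even length conditioned to lie in $[F_d,F_d]$. The rank of a finite group of Lie type means the rank of the ambient algebraic group. Twisted groups, including those of Suzuki and Ree, are allowed.

\begin{theorem}
\label{main}
For all $d\geq2$ and $r\geq1$ there is a constant $A$ such that, for every $N$, a random word of length $n$ is surjective on all finite simple groups of Lie type of rank at most $r$ and order at least $N$ with probability at least $1-A/N-o(1)$ as $n\to\infty$. The same holds for a random commutator word.
\end{theorem}

Thus the largest group on which a typical word fails does not even grow with the length of the word. The error cannot be reduced to $o(1)$, because the laws of any one finite group form a subgroup of finite index in $F_d$.

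On a simple algebraic group every nontrivial word is dominant~\cite{Bo}. Whether it is surjective on $\PGL_m(\C)$ is a well-known problem, see~\cite{KKMP,GKP}. Only words in $[F_d,F_d]$ are at issue, since power maps on $\PGL_m(\C)$ are onto. Bandman and Zarhin~\cite{BZ} treated $m=2$ for words outside the second derived subgroup. We obtain a positive answer for almost all words, with no restriction on the rank.

\begin{theorem}
\label{algebraic}
Let $d\geq2$. With probability tending to $1$, a random commutator word is surjective on every adjoint simple algebraic group over every algebraically closed field. For $d\geq3$ the same holds for a random word.
\end{theorem}

Both theorems come from a criterion which applies to individual words. Write $w$ as a product of letters, not necessarily reduced, and let $\varphi\colon F_d\to\Z$ be a homomorphism with $\varphi(w)=0$. The substitution $x_1\mapsto at^{\varphi(x_1)}$, $x_i\mapsto t^{\varphi(x_i)}$ for $i>1$, turns $w$ into
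\begin{equation}
\label{W}
W(t,a)=\prod_j t^{h_j}a^{\varepsilon_j}t^{-h_j},
\end{equation}
with one factor for each letter $x_1^{\varepsilon_j}$ of $w$. The \emph{height} $h_j$ is the value of $\varphi$ on the prefix which precedes this letter if $\varepsilon_j=1$, and on the prefix which ends with it if $\varepsilon_j=-1$. Put
\[
\ell=\sum_j(2|h_j|+1),\qquad \Delta(s)=\sum_j\varepsilon_js^{h_j}.
\]

We call $w$ \emph{peaked} if the choices above, and the numbering of the variables, can be made so that the largest and the smallest height are distinct and each occurs once. For example, every Engel word $[x_1,x_2,\ldots,x_2]$ is peaked: take $\varphi(x_1)=0$, $\varphi(x_2)=1$. This is essentially Brown's condition~\cite{Br} for a two-generator one-relator group to fibre over $\Z$.

Brown's condition fails for a positive proportion of words in two letters~\cite{DT}, so we need a weaker one. For $C\geq1$ we call $w$ \emph{$C$-separated} if, for some such choices, there are integers $h_-<h_+$ and a real number $c\geq0$ such that all heights lie in $[h_-,h_+]$ and
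\begin{itemize}
\item after a cyclic permutation of the factors in~\eqref{W} we have $W=W_1W_2$, where all heights in $W_1$ exceed $h_-+Cc$ and all heights in $W_2$ are less than $h_+-Cc$;
\item the coefficients of $\Delta$ in degrees at least $h_+-c$ have greatest common divisor $1$, and so do those in degrees at most $h_-+c$.
\end{itemize}
A peaked word is $C$-separated for every $C$, with $c=0$.

A field $K$ is \emph{large}~\cite{Pop} if every $K$-curve with a smooth $K$-point has infinitely many $K$-points. Algebraically closed fields, $\mathbb{R}$ and $\mathbb{Q}_p$ are large.

\begin{theorem}
\label{criterion}
For every $r$ there is $C$ such that the following hold for each $C$-separated word $w$.
\begin{enumerate}
\item[(i)] If $G$ is a split simply connected simple algebraic group of rank at most $r$ over a large field $K$, then every noncentral element of $G(K)$ is a value of $w$ on $G(K)$.
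\item[(ii)] The word $w$ is surjective on every finite simple group of Lie type of rank at most $r$ and order greater than $\ell^{C}$.
\end{enumerate}
\end{theorem}

In particular Engel words are surjective on all adjoint simple groups over algebraically closed fields, which answers the question recorded in~\cite[Remark~3.11]{GKP}. The remaining two ingredients are probabilistic.

\begin{theorem}
\label{random}
Let $d\geq2$ and $C\geq1$. With probability tending to $1$, a random word of length $n$ is $C$-separated with $\ell\leq n^4$. For a random commutator word, and for a random word when $d\geq3$, one can replace ``$C$-separated'' by ``peaked''.
\end{theorem}

\begin{theorem}
\label{small}
Fix $d\geq2$, $r$ and $C$. There is $A_0$ such that, for all large $n$ and every finite simple group $G$ of Lie type of rank at most $r$ with $|G|\leq n^C$, a random word or random commutator word of length $n$ fails to be surjective on $G$ with probability at most $A_0|G|^{-2}$.
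\end{theorem}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{algebraic}]
Take $C$ from Theorem~\ref{criterion}. By Theorem~\ref{random}, with probability $1-o(1)$ the word is surjective on all the finite groups in question of order greater than $n^{4C}$. For the orders between $N$ and $n^{4C}$ we add up the bounds of Theorem~\ref{small}. There are at most two simple groups of any order, so the sum is $O(1/N)$. This proves Theorem~\ref{main}.

A peaked word satisfies Theorem~\ref{criterion}(i) for all $r$. Over an algebraically closed field the simply connected group maps onto the adjoint group, so Theorem~\ref{algebraic} follows from Theorem~\ref{random}.
\end{proof}

\section{Proof of Theorem~\ref{criterion}}

The values of $W$, and of its cyclic permutations, are values of $w$, so we work with $W=W_1W_2$. The idea is to send $t$ to infinity in a maximal torus. If $a$ is chosen suitably, then $W_1$ tends to a prescribed lower unipotent element and $W_2$ to a prescribed upper unipotent element. This gives solutions of $W=g$ at infinity, which we then deform to solutions in the group.

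Let $G$ be a split simply connected simple group of rank at most $r$ over a field $k$. Let $T$ be a split maximal torus, with root system $\Phi$ and root subgroups $U_\alpha$, and let $U^+$, $U^-$ be the usual opposite maximal unipotent subgroups. We write $\hgt\alpha$ for the height of a positive root.

For part (ii) we take $k=\overline{\F}_p$. With finitely many exceptions, the simple groups concerned are the groups $G^\sigma/Z(G^\sigma)$, where $\sigma=\tau\circ\Fr_Q$. Here $\Fr_Q$ is the standard Frobenius map for a power $Q>1$ of $p$, and $\tau$ is an endomorphism defined over $\F_p$ which preserves $T$ and $U^\pm$ and permutes the root subgroups. Either $\tau$ is a graph automorphism, possibly trivial, or $\tau^2=\Fr_p$. Put $q=Q$ in the first case and $q=Q\sqrt p$ in the second, so that $\sigma^6=\Fr_{q^6}$.

We use the following case of the Gauss decomposition with prescribed semisimple part, due to Ellers and Gordeev (see~\cite{EG,CEG}).
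\begin{quote}
If $k$ is infinite, every noncentral element of $G(k)$ is conjugate in $G(k)$ to an element of $U^-(k)U^+(k)$. For large $q$, every noncentral element of $G^\sigma$ is conjugate in $G^\sigma$ to an element of $(U^-)^\sigma(U^+)^\sigma$.
\end{quote}
So it suffices to show that these products are values of $W$.

We first add a point at infinity to $T$. In the real span of the cocharacters, choose a rational polyhedral cone $\Sigma$ of full dimension, with $\Sigma\setminus\{0\}$ inside the open dominant chamber, which is preserved by every possible $\tau$. Up to positive scalars the maps induced by the $\tau$ generate a finite group, so we obtain $\Sigma$ by taking any cone with the other properties and adding up its images. The choice depends only on $\Phi$.

Let $M$ be the monoid of characters of $T$ which are nonnegative on $\Sigma$. It contains the positive roots. The toric variety $\overline T=\Spec k[M]$ is normal, contains $T$ as a dense open subset, and has a point $o$ at which all nontrivial elements of $M$ vanish. The map $\sigma$ extends to $\overline T$ and fixes $o$.

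\begin{lemma}
\label{limit}
Suppose that $C$ is large in terms of $\Phi$. There are an open neighbourhood $B$ of $o$ in $\overline T$ and automorphisms $a_t^\pm$ of the varieties $U^\pm$, depending regularly on $t\in T_0=B\cap T$, such that
\[
\Psi(t,u,v)=W\big(t,\,a_t^-(u)\,a_t^+(v)\big)
\]
extends to a morphism $B\times U^-\times U^+\to G$ with $\Psi(o,u,v)=uv$.

The maps $a_t^\pm$ restrict to automorphisms of every closed $T$-stable subgroup of $U^\pm$, regarded as a variety. In the setting of (ii), $\sigma(B)=B$ and $\sigma\circ a_t^\pm=a_{\sigma(t)}^\pm\circ\sigma$.
\end{lemma}

\begin{proof}
For $b$ in $U^+$ and in $U^-$ respectively, put
\[
W^+(t,b)=W_2(t,t^{-h_-}bt^{h_-}),\qquad W^-(t,b)=W_1(t,t^{-h_+}bt^{h_+}).
\]
Define polynomials over $k$ by
\[
f^+(s)=\sum_{j\text{ in }W_2}\varepsilon_js^{h_j-h_-},\qquad f^-(s)=\sum_{j\text{ in }W_1}\varepsilon_js^{h_+-h_j}.
\]
All factors of height at most $h_-+c$ lie in $W_2$, and all those of height at least $h_+-c$ lie in $W_1$. The condition on $\Delta$ therefore gives $f^\pm=s^{\nu_\pm}f_0^\pm$ with $\nu_\pm\leq c$ and $f_0^\pm(0)\neq0$. Let $B$ be the open set on which $f_0^+(\alpha)f_0^-(\alpha)\neq0$ for all positive roots $\alpha$. It contains $o$.

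Use the standard coordinates $b_\alpha$ on $U^+=\prod_{\alpha>0}U_\alpha$. Conjugation by $t$ multiplies $b_\alpha$ by $\alpha(t)$. By the commutator relations, the $\alpha$-coordinate of $W^+(t,b)$ is
\begin{equation}
\label{triangular}
f^+(\alpha(t))\,b_\alpha+P_\alpha,
\end{equation}
where $P_\alpha$ is a $k[M]$-linear combination of monomials $b_{\beta_1}\cdots b_{\beta_m}$ with $m\geq2$ and $\beta_1+\cdots+\beta_m=\alpha$. This system is triangular. Hence for $t\in T_0$ the map $b\mapsto W^+(t,b)$ has an inverse $\theta_t^+$, which is regular in all variables. Define $\theta_t^-$ from $W^-$ in the same way, and set
\[
a_t^+(v)=t^{-h_-}\theta_t^+(v)\,t^{h_-},\qquad a_t^-(u)=t^{-h_+}\theta_t^-(u)\,t^{h_+}.
\]
Thus $W_1(t,a_t^-(u))=u$ and $W_2(t,a_t^+(v))=v$.

A closed $T$-stable subgroup of $U^\pm$ is the product of the root subgroups which it contains~\cite[14.4]{LAG}. It is mapped into itself by $W^\pm(t,\cdot)$, and onto itself by~\eqref{triangular}. The map $\sigma$ permutes the positive roots up to powers of $p$, and $f_0^\pm$ have coefficients in $\F_p$, so $\sigma(B)=B$. Finally $\sigma$ commutes with $W^\pm$, and hence with $\theta^\pm$ and $a^\pm$.

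It remains to extend $\Psi$. Regard $t,u,v$ as generic points. Take $\lambda\in\Sigma\setminus\{0\}$, scaled so that the least value of a simple root on $\lambda$ is $1$. These $\lambda$ form a compact set. Define a valuation on the function field of $T\times U^-\times U^+$ by
\[
\val\Big(\sum_\chi c_\chi\chi\Big)=\min\{\langle\chi,\lambda\rangle: c_\chi\neq0\},\qquad c_\chi\in k[U^-\times U^+].
\]
Then $\hgt\alpha\leq\val\alpha\leq R$ for all positive roots, with $R$ depending only on $\Phi$. Also $\val f_0^\pm(\alpha)=0$, so $\val f^\pm(\alpha)\leq Rc$. Induction on $\hgt\alpha$ in~\eqref{triangular} shows that the coordinates of $b=\theta_t^+(v)$ satisfy
\[
\val b_\alpha\geq-(2\hgt\alpha-1)Rc.
\]
Indeed both $v_\alpha$ and, since $m\geq2$, each term of $P_\alpha$ have valuation at least $-(2\hgt\alpha-2)Rc$.

Put $\kappa=2Rc$. Let $U_\kappa^\pm$ consist of the points of $U^\pm$ over the function field whose coordinate at $\pm\alpha$ has valuation at least $-\kappa\hgt\alpha$ for all $\alpha>0$. These sets are groups, by the commutator relations. We have shown that $\theta_t^+(v)\in U_\kappa^+$, and likewise $\theta_t^-(u)\in U_\kappa^-$.

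Embed $G$ as a closed subgroup of a special linear group, by a representation defined over $\Z$ in which $T$ is diagonal. For $b\in U^+$, each entry of $b-1$ is a linear combination of monomials $b_{\beta_1}\cdots b_{\beta_m}$ with $m\geq1$ and $\sum\hgt\beta_i\leq D$, where $D$ depends only on $\Phi$. The same holds for $U^-$. Consequently:
\begin{itemize}
\item the entries of an element of $U_\kappa^\pm$ have valuation at least $-D\kappa$;
\item if $b\in U_\kappa^\pm$ and $i>\kappa$, the entries of $t^{\pm i}bt^{\mp i}-1$ have valuation at least $i-\kappa$.
\end{itemize}

Assume that $C\geq2R(2D+1)$, and let $a=a_t^-(u)a_t^+(v)$. The $j$-th factor of $W_1(t,a)$ is the product, in some order, of
\[
\gamma_j=t^{h_j-h_+}\theta_t^-(u)^{\varepsilon_j}t^{h_+-h_j}\in U_\kappa^-
\quad\text{and}\quad
\delta_j=t^{h_j-h_-}\theta_t^+(v)^{\varepsilon_j}t^{h_--h_j}.
\]
Since $\prod\gamma_j=u$, we can write $W_1(t,a)=\big(\prod g_j\delta_jg_j^{-1}\big)u$ with $g_j\in U_\kappa^-$. The entries of $g_j(\delta_j-1)g_j^{-1}$ have valuation at least
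\[
h_j-h_--(2D+1)\kappa>Cc-(2D+1)\kappa\geq0.
\]
So all entries of $W_1(t,a)-u$ have positive valuation. By symmetry the same is true of $W_2(t,a)-v$, and therefore of $\Psi-uv$.

An entry of $\Psi-uv$ is a fraction whose denominator is a product of functions $f_0^\pm(\alpha)$ and whose numerator lies in $k[T\times U^-\times U^+]$. Every character occurring in the numerator is positive on $\lambda$. As $\lambda$ was arbitrary, these characters are nontrivial elements of $M$. Hence the entry is regular over $B$ and vanishes over $o$.
\end{proof}

To deform a solution at infinity we need smoothness. This may fail in $G$ itself, but it always holds in a suitable subgroup.

By a \emph{subsystem subgroup} we mean a subgroup generated by the groups $U_{\alpha}$ and $U_{-\alpha}$ for $\alpha$ in some set of roots. Such a subgroup is connected, perfect, normalized by $T$ and stable under the Chevalley involution. Its unipotent radical is a product of root subgroups and is stable under the involution, so it is trivial. Thus subsystem subgroups are split semisimple groups.

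Fix $u\in U^-(k)$ and $v\in U^+(k)$, not both trivial. There is a smallest subsystem subgroup $L$ containing them: use the roots which occur in the smallest closed $T$-stable subgroups of $U^-$ and $U^+$ containing $u$ and $v$. Let $\widetilde L$ be the simply connected cover of $L$. We identify the groups $V^\pm=L\cap U^\pm$ with the corresponding maximal unipotent subgroups of $\widetilde L$, and let $\tilde g$ be the product $uv$ computed in $\widetilde L$.

\begin{lemma}
\label{smooth}
The map $\widetilde L\times V^-\times V^+\to\widetilde L$ given by $(z,u',v')\mapsto zu'v'z^{-1}$ has surjective differential at $(1,u,v)$.
\end{lemma}

\begin{proof}
We may assume that $k$ is algebraically closed. Let $S$ be the maximal torus of $\widetilde L$ which maps into $T$, and write the Lie algebra of $\widetilde L$ as $\mathfrak l=\mathfrak n^-\oplus\mathfrak s\oplus\mathfrak n^+$. After the translation $x\mapsto u^{-1}xv^{-1}$, the image of the differential becomes
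\[
\mathfrak n^-+\mathfrak n^++\big(\Ad(u^{-1})-\Ad(v)\big)\mathfrak l.
\]
Let $\eta\in\mathfrak l^*$ annihilate this space. Then $\eta$ vanishes on $\mathfrak n^\pm$, and $\eta\circ\Ad(u^{-1})=\eta\circ\Ad(v)$. The left side agrees with $\eta$ on $\mathfrak n^-\oplus\mathfrak s$ and the right side agrees with $\eta$ on $\mathfrak s\oplus\mathfrak n^+$, so both equal $\eta$.

The stabilizer $H$ of $\eta$ therefore contains $u$, $v$ and $S$. In particular $H\cap V^\pm$ are products of root subgroups. A root subgroup $U_\alpha$ fixes $\eta$ if and only if $\eta([E_\alpha,E_{-\alpha}])=0$, where $E_{\pm\alpha}$ are root vectors. This condition is the same for $\alpha$ and $-\alpha$. So the image of $H$ in $L$ contains a subsystem subgroup containing $u$ and $v$, and the minimality of $L$ gives $H=\widetilde L$. Thus $\eta$ vanishes on all the $[E_\alpha,E_{-\alpha}]$. These span $\mathfrak s$ because $\widetilde L$ is simply connected, so $\eta=0$.
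\end{proof}

\medskip

We return to Theorem~\ref{criterion}. The conjugation action of $T$ on $L$ lifts to $\widetilde L$, so~\eqref{W} defines $W(t,a)\in\widetilde L$ for $t\in T$ and $a\in\widetilde L$. The formula of Lemma~\ref{limit} then gives a lift $\widetilde\Psi\colon T_0\times V^-\times V^+\to\widetilde L$ of $\Psi$. Since $\widetilde L\to L$ is finite and $B\times V^-\times V^+$ is normal, $\widetilde\Psi$ extends to all of $B\times V^-\times V^+$. The element $\widetilde\Psi(o,u',v')(u'v')^{-1}$ lies in the finite kernel of $\widetilde L\to L$, so it does not depend on $(u',v')$. It equals $1$ because $\widetilde\Psi(t,1,1)=1$ for all $t$. Let
\[
Y=\{(t,z,u',v')\in B\times\widetilde L\times V^-\times V^+:\ z\widetilde\Psi(t,u',v')z^{-1}=\tilde g\}.
\]
Then $P=(o,1,u,v)$ lies in $Y$. By Lemma~\ref{smooth} and the Jacobian criterion, the projection $Y\to B$ is smooth at $P$.

To prove (i), let $k=K$. A cocharacter in the interior of $\Sigma$ extends to a morphism $\mathbb A^1\to\overline T$ sending $0$ to $o$. The pullback of $Y$ is smooth over $\mathbb A^1$ at the $K$-point $P$. So it contains an irreducible $K$-curve through $P$ which is \'etale over $\mathbb A^1$ at $P$. As $K$ is large, this curve has a $K$-point which does not lie over $0$. Its image in $Y$ has $t\in T_0(K)$, and gives $z,a\in G(K)$ with $zW(t,a)z^{-1}=uv$. This proves (i).

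To prove (ii), suppose that $\sigma$ fixes $u$ and $v$. Then $\sigma(L)=L$. Since $L$ is stable under $\Fr_p$, it is stable under $\tau$ as well. These endomorphisms lift uniquely to $\widetilde L$~\cite[9.16]{St}. Now $\sigma$ acts on $Y$ and fixes $P$, and it is a homeomorphism because $\sigma^6$ is a Frobenius map.

As $B$ is normal, $Y$ is normal at $P$. So exactly one irreducible component of $Y$ passes through $P$, and this component is $\sigma$-stable. It meets the part of $Y$ lying over $T_0$, since smooth maps are open. The maps $a_t^\pm$ identify that part $\sigma$-equivariantly with an open subset of
\[
X=\{(t,z,b^-,b^+)\in Z:\ zW(t,b^-b^+)z^{-1}=\tilde g\},\qquad Z=T\times\widetilde L\times V^-\times V^+.
\]
Hence $X$ has a $\sigma$-stable irreducible component $X_0$. Any point of $X_0^\sigma$ exhibits $uv$ as a value of $W$ on $G^\sigma$. Since $|G^\sigma|\leq q^{O_r(1)}$ and $\ell\geq2$, the following Lang--Weil estimate completes the proof of (ii), after enlarging $C$. A similar use of the trace formula for the Suzuki and Ree groups appears in~\cite[\S2]{LST2}.

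\begin{lemma}
\label{points}
There is $C'$, depending only on $r$, such that $X_0^\sigma\neq\emptyset$ whenever $q>\ell^{C'}$.
\end{lemma}

\begin{proof}
Implied constants depend only on $r$. There are finitely many possible types of $\widetilde L$. Using matrix entries as coordinates, we embed $Z$ over $\F_p$ as a closed subvariety of bounded degree in $\mathbb A^m$, with $m$ bounded, so that $X$ is cut out by equations of degree $O(\ell)$. By B\'ezout's inequality $X_0$ has degree at most $\ell^{O(1)}$. It is therefore the zero set of $m+1$ polynomials of degree at most $\ell^{O(1)}$. By Katz~\cite{Ka}, the compactly supported \'etale Betti numbers of the zero set of $e$ polynomials of degree at most $\delta$ in $\mathbb A^m$ add up to at most $6\cdot2^e(e\delta+3)^{m+1}$. So for $X_0$ their sum is some $\beta\leq\ell^{O(1)}$.

We claim that
\begin{equation}
\label{trace}
|X_0^\sigma|=\sum_i(-1)^i\tr\big(\sigma\mid H_c^i(X_0)\big).
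\end{equation}
If $\tau$ has finite order, then $\sigma$ is a Frobenius map and this is Grothendieck's formula. If $\tau^2=\Fr_p$, embed $Z$ in $\mathbb P^m\times\mathbb P^m$ by $x\mapsto(x,\tau x)$. Then $\tau$ extends as $(x,y)\mapsto(y,\Fr_px)$, and $\sigma=\tau\circ\Fr_Q$ extends to a bijective endomorphism with zero differential. On a closed $\sigma$-stable subvariety it has finitely many fixed points, and it pulls back the maximal ideal of each into its square. For such a contracting endomorphism of a proper variety the Lefschetz--Verdier formula holds with every local term equal to $1$~\cite[\S\S1.2, 2.1]{Va}. Applying this to the closure of $X_0$ and to its boundary gives~\eqref{trace}.

Since $\sigma^6=\Fr_{q^6}$, Deligne's theorem~\cite[3.3.1]{De} shows that the eigenvalues of $\sigma$ on $H_c^i(X_0)$ have absolute value at most $q^{i/2}$. As $X_0$ is irreducible, its top cohomology is one-dimensional, with an eigenvalue of absolute value $q^{\dim X_0}$. So the right side of~\eqref{trace} is nonzero when $q>\beta^2$.
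\end{proof}

\begin{remark}
A bound polynomial in $\ell$ is needed in Theorem~\ref{criterion}(ii): if $m$ is the exponent of a finite group, then $[x_1,x_2^m]$ is a peaked law of that group. More generally, given any $w$, choose $\varphi\neq0$ with $\varphi(w)=0$ and number the variables so that $\varphi(x_2)\neq0$. Then $w[x_1,x_2^{mi}][x_1,x_2^{-mi}]$ is peaked for large $i$ and induces the same map as $w$. So the words of~\cite{KN,Lu}, which have few values on one group, can be chosen to be surjective on all large groups of each rank.
\end{remark}

\begin{remark}
We have shown that $w$ takes all noncentral values on $G^\sigma$ for large $q$. By~\cite[Theorem~2]{LST2}, the distribution of $w$ therefore tends to the uniform one in the $L^1$ norm on the finite simple groups of Lie type of rank at most $r$. With Theorem~\ref{random} this extends Larsen's theorem~\cite{La} to all characteristics at once, and to commutator words.
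\end{remark}

\section{Proof of Theorem~\ref{random}}

In this section words are strings of letters, and we write $y=x_1$, $x=x_2$. Let $S_k\in\Z^d$ be the vector of exponent sums of the first $k$ letters, and put $e=(e_1,\ldots,e_d)=S_n$. We view $\varphi$ as a linear form and put $\|\varphi\|=\max|\varphi(x_i)|$. Every height is one of the numbers $\varphi(S_k)$.

We use the following standard facts about the simple random walk. The path $S_{\lfloor ns\rfloor}/\sqrt n$, $0\leq s\leq1$, converges in law to a Brownian motion $b(s)$, and $b(s)-sb(1)$ is a Brownian bridge independent of $b(1)$. Conditioned on $e=0$, the path converges to a Brownian bridge. For even $n$ the probability that $e=0$ decreases with $n$ and is of order $n^{-d/2}$.

Group the letters into pairs, in positions $2i-1$ and $2i$. Call a pair \emph{mixed} if it is $xy$ or $yx$. In both of our models, with probability tending to $1$,
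\begin{equation}
\label{mixed}
\text{among any $\lceil\log^2n\rceil$ consecutive pairs there is a mixed one.}
\end{equation}
Indeed, without conditioning, the probability of failure decays faster than any power of $n$. By~\eqref{mixed} the extreme heights are within $O(\|\varphi\|\log^2n)$ of the extreme values of $\varphi(S_k)$.

\medskip

We first treat commutator words, and random words with $d\geq3$, by adapting an insertion argument of Sapir and \v Spakulov\'a~\cite{SS}. Fix $J$. For $1\leq i\leq J$ define $\varphi_i$ by the coefficient vector
\[
(i,1,0,\ldots,0)\qquad\text{or}\qquad(ie_2,\ e_3-ie_1,\ -e_2,0,\ldots,0)
\]
in the two cases respectively. Then $\varphi_i(e)=0$. After division by $\sqrt n$ in the second case, these forms converge in law to forms which are independent of the limiting bridge. Almost surely the limits are pairwise linearly independent and nonzero on $x$.

Two linearly independent forms almost surely do not attain extreme values on a Brownian bridge at the same time. For such a time would be interior, and near it a planar Brownian path would stay on both sides in a cone of angle less than $\pi$ with vertex on the path. This almost surely does not happen~\cite{Ev}. It follows that the following event $\mathcal E$ has probability tending to $1$:
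\begin{quote}
All $\varphi_i(x)$ are nonzero. Whenever $i\neq j$ and $\varphi_i(S_k)$ is maximal or minimal, the number $\varphi_j(S_k)$ lies between the extreme heights for $\varphi_j$, at distance more than $\|\varphi_j\|$ from both.
\end{quote}

Call $i$ \emph{good} for a word if $\varphi_i$ shows that the word is peaked. Let $\mathcal B$ be the set of words of length $n$ in $\mathcal E$ with no good index. Given $w\in\mathcal B$ and $i\leq J$, let $\epsilon$ be the sign of $\varphi_i(x)$. Insert
\[
x^{\epsilon}yx^{-\epsilon}y^{-1}\qquad\text{and}\qquad x^{-\epsilon}yx^{\epsilon}y^{-1}
\]
at the first time when $\varphi_i(S_k)$ is maximal and minimal, respectively. The resulting word $w'$ has length $n+8$. It has the same $e$, and so the same forms $\varphi_j$, and the old letters keep their heights.

For $\varphi_i$, the two inserted letters $y$ are the unique highest and the unique lowest one, so $i$ is good for $w'$. For $j\neq i$ all the new heights lie strictly between the old extremes, so $j$ is still not good. Thus $w'$ determines $i$, then the places of insertion, and then $w$.

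Hence $J|\mathcal B|$ is at most the number of words of length $n+8$ in the model. In both models this is at most $(2d)^8$ times the number of words of length $n$. So the probability that no index is good is at most $(2d)^8/J+o(1)$, and $J$ is arbitrary. Also $\ell\leq n(2n\|\varphi_i\|+1)\leq n^4$ for large $n$.

\medskip

There remain random words with $d=2$. Take $\varphi(y)=e_2$ and $\varphi(x)=-e_1$, so that again $\ell\leq n^4$ for large $n$. With probability tending to $1$ we have
\begin{equation}
\label{size}
\varphi(x)\neq0,\qquad\|\varphi\|\leq\sqrt n\log n.
\end{equation}
Let $h_+$ and $h_-$ be the maximum and the minimum of $\varphi(S_k)$. The process $\varphi(S_{\lfloor ns\rfloor})/n$ converges to a nonzero random multiple of a one-dimensional bridge, which almost surely attains its maximum once and its minimum once. So for each $\delta>0$ there is $\rho>0$ such that, with probability at least $1-\delta$ for large $n$, the word can be cut into two parts with $\varphi(S_k)>h_-+\rho n$ throughout one and $\varphi(S_k)<h_+-\rho n$ throughout the other. This is the first condition for being $C$-separated, with $c=\rho n/C$. It also gives $h_+-h_->c$.

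For the second condition, fix the two letters of each pair but not their order, and fix the last letter if $n$ is odd. This determines $\varphi$ and all $S_{2i}$. Put $h_0=\max\varphi(S_{2i})$, so $0\leq h_+-h_0\leq\|\varphi\|$. We may assume~\eqref{mixed}, \eqref{size} and that some $\varphi(S_{2i})$ is less than $h_0-c/2$, all of which depend only on the data just fixed.

At the starting points of successive mixed pairs the values of $\varphi$ differ by $O(\sqrt n\log^3n)$. So for large $n$ we can select at least $n^{1/3}$ mixed pairs which start at distinct values $h\in[h_0-c/2,h_0]$. Fix the order in all other pairs. The orders of the selected pairs are independent and uniform. Changing the pair at $h$ from $yx$ to $xy$ adds
\[
s^h\big(s^{\varphi(x)}-1\big)
\]
to $\Delta$. These Laurent polynomials are linearly independent modulo every prime, and involve only degrees at least $h_0-3c/4\geq h_+-c$.

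Hence a given prime divides all the coefficients of $\Delta$ in degrees at least $h_0-3c/4$ with probability at most $2^{-n^{1/3}}$. The coefficients are bounded by $n$ in absolute value, so if their greatest common divisor is not $1$, then some prime $p\leq n$ divides them all. This has probability at most $n2^{-n^{1/3}}$. The same argument applies at the bottom. Since $\delta$ is arbitrary, Theorem~\ref{random} follows.

\section{Proof of Theorem~\ref{small}}

We show that the values of a random word at boundedly many inequivalent generating tuples are nearly independent. As in~\cite{Lu}, the starting point is a lemma of P.~Hall~\cite{Ha}: if $m$ generating $d$-tuples of $G$ lie in different orbits of $\Aut(G)$, then the homomorphism $F_d\to G^m$ which they define is onto.

\begin{lemma}
\label{mixing}
Fix $m$. For large $n$, every $G$ as in Theorem~\ref{small} and every epimorphism $F_d\to G^m$, the image of a random word or random commutator word of length $n$ is within $e^{-\sqrt n}$ of the uniform distribution in total variation.
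\end{lemma}

\begin{proof}
Every connected Cayley graph of $G$ has diameter $(\log|G|)^{O_r(1)}$ by~\cite{BGT,PS}, and passing to $G^m$ multiplies this bound by $O_{m,r}(1)$ by~\cite{Do}. So the diameter $D$ of $G^m$ with respect to the images of the letters is at most a fixed power of $\log n$.

Let $\pi$ be a nontrivial irreducible unitary representation of $G^m$, and let $\chi$ be a unitary character of $\Z^d$. Consider the self-adjoint operator
\[
M_\chi=\frac1{2d}\sum_{s}\chi(s)\pi(s),
\]
where $s$ runs over the $2d$ letters. If $\xi$ is a unit eigenvector with eigenvalue $\pm(1-\delta)$, then $\sum_s\|\chi(s)\pi(s)\xi\mp\xi\|^2=4d\delta$. Hence every element of $G^m$ sends $\xi$ to within $2D\sqrt{d\delta}$ of a unit multiple of $\xi$. On the other hand $G^m$ is perfect, so the average of $|\langle\pi(g)\xi,\xi\rangle|^2$ is $1/\dim\pi\leq1/2$. Therefore $2D\sqrt{d\delta}\geq1/4$, and
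\[
\|M_\chi\|\leq1-\frac1{64dD^2}.
\]
For a random word the expectation of $\pi(w)$ is $M_1^n$. For a random commutator word it is $\int M_\chi^n\,d\chi$ divided by the probability that all exponent sums vanish, which is of order $n^{-d/2}$. Since $|G^m|\leq n^{Cm}$, the lemma follows by Fourier inversion.
\end{proof}

We may assume that $|G|$ is large in terms of $r$, by increasing $A_0$. Then at least half of all pairs generate $G$~\cite{LS}, and $|\Out(G)|=O_r(\log|G|)$. So the number $\Omega$ of $\Aut(G)$-orbits of generating $d$-tuples is at least a constant times $|G|/\log|G|$. Also, by~\cite{LaS} there is $\gamma=\gamma(r)>0$ such that every nontrivial complex representation of $G$ has degree at least $|G|^{2\gamma}$. Hence every conjugacy class $\mathcal C\neq\{1\}$ has at least $|G|^{2\gamma}$ elements.

Choose one tuple from each orbit, and let $I$ be the number of these at which the value of $w$ lies in $\mathcal C$. Put $\mu=\Omega|\mathcal C|/|G|$, so that $\mu\geq|G|^\gamma$, and fix an integer $m\geq3/\gamma$. If the $\Omega$ values were independent and uniform, $I$ would be binomial with mean $\mu$, and the expectation of $(I-\mu)^{2m}$ would be $O_m(\mu^m)$.

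The expansion of $(I-\mu)^{2m}$ has $\Omega^{2m}\leq n^{2mdC}$ terms. Each is bounded by $1$ and involves at most $2m$ tuples. By Lemma~\ref{mixing} the true expectation is therefore also $O_m(\mu^m)$ for large $n$. Markov's inequality shows that $I=0$ with probability $O_m(\mu^{-m})=O_r(|G|^{-3})$. Summing over the fewer than $|G|$ classes $\mathcal C$ proves Theorem~\ref{small}.

\begin{remark}
For peaked words the rank enters Theorem~\ref{criterion} only through the point count in Lemma~\ref{points}, which needs $q$ to be large in terms of the rank. Our method therefore gives no information on Shalev's question for alternating groups, or for classical groups of large rank over a small field.
\end{remark}

\end{document}
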